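# Classification of the Compactifications of $\mathcal M_{g,n}$ by $A_r$-Stable Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the open substacks of the stack $\mathcal M^r_{g,n}$ of $A_r$-stable pointed curves that admit a proper good moduli space. The classification holds for every $r$, provided that $n\ge3$, or $n\geq 1$ and $g\ge4$. These substacks are given by sets of signed words in hyperelliptic tails and bridges that satisfy four explicit axioms. This answers a question of Gori, Modin and Pernice in that range. For $r\ge5$ the number of such compactifications is doubly exponential in $g$, while those with a projective moduli space contain no singularity worse than $A_7$.

## 1. Introduction

Let $\mathcal M^r_{g,n}$ be the stack of $n$-pointed curves of genus $g$ with at worst $A_r$-singularities and ample log-dualizing sheaf, over an algebraically closed field $k$ of characteristic $0$. By a *compactification* we mean a non-empty open substack with a proper good moduli space.

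In [GMP1, GMP2, GMP3], Gori, Modin and Pernice described the local geometry of $\mathcal M^r_{g,n}$ and found obstructions to the existence of good moduli spaces. They singled out an open substack $\mathcal U^r_{g,n}$ and proved that it is a compactification for $r\le5$. The question behind their series, stated at the beginning of [GMP3], is to classify all compactifications. In arbitrary genus this has been carried out only for $r\le3$ [Gor].

We answer the question for pointed curves and every $r$. An isotrivial degeneration contracts some hyperelliptic tails and bridges to singular points, and replaces some singular points by such subcurves. The two operations alternate along chains, and we call the topological type of such a chain a *move*. There are finitely many moves. A *rule* is a set $\mathfrak A$ of permitted moves satisfying the four combinatorial axioms of Definition 3.1. It defines the locus $\mathcal U_{\mathfrak A}$ of curves on which no forbidden move occurs.

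**Main Theorem.** *Let $n\ge1$, and let $g$ and $r$ be arbitrary.*

1. *For every rule $\mathfrak A$, the locus $\mathcal U_{\mathfrak A}$ is open in $\mathcal M^r_{g,n}$ and admits a proper good moduli space.*
2. *If $n\ge3$ or $g\ge4$, every compactification is $\mathcal U_{\mathfrak A}$ for some rule $\mathfrak A$.*

The rule can be read off from the stack, up to an ambiguity next to subcurves of genus at most two (Remark 6.5). The theorem has the following consequences.

**Corollary.** *Let $n\ge1$.*

1. *The stack $\mathcal U^r_{g,n}$ admits a proper good moduli space for every $r$, as conjectured in [GMP3, Conjecture 1.1].*
2. *Fix $n$ and $r\ge5$. There are constants $1<c<c'$ such that, for large $g$, the number of compactifications lies between $2^{c^g}$ and $2^{c'^g}$. The lower bound holds already for those whose moduli space is not a scheme.*
3. *A compactification with projective moduli space contains no singularity worse than $A_7$.*

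### Models over a valuation ring

We do not extend families over $\Theta_R$ and $\overline{\mathrm{ST}}_R$ one at a time. Instead we study all $A_r$-stable models of a fixed curve over a valued field. They form a connected union of finitely many polyhedra. A rule gives a piecewise linear function on this union, whose local maxima are the models with special fiber in $\mathcal U_{\mathfrak A}$. At each model, the relevant ascending directions lie in a single polyhedron. A mountain pass argument then shows that the local maxima form one face. Openness and the valuative criteria of [AHLH] all follow from this.

### Relation with previous works

The classification of modular compactifications was begun by Smyth [Smy]. In genus one, the Gorenstein case was settled in [BKN] for Deligne–Mumford stacks and in [BDLP] for good moduli spaces. In arbitrary genus, the first steps of the Hassett–Keel program [AFSW] and the stacks of [CTV] and [Gor] are compactifications in our sense.

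We rely on the equivariant deformation theory of [GMP1]. The first three exclusions in our last axiom generalize obstructions found in [GMP2], whose appendix contains a related analysis of signs along chains. A toric approach to the classification is proposed in [GMP3], and open subsets with good torus quotients have a classical combinatorial description; see [BH]. The new point here is the passage from the toric charts to the whole stack. Lemma 5.4 is a special case of a statement that [BDLP] attributes to forthcoming work of Rydh; we prove the case we need.

### Outline of the paper

Section 2 introduces moves and the local geometry, and Section 3 defines rules. Section 4 describes the models of a curve. The two parts of the Main Theorem are proved in Sections 5 and 6, and the Corollary in Section 7. Appendix A contains the combinatorics.

### Future directions

We do not treat $n=0$, where a chain can close up and our construction of weights breaks down. Part (2) also leaves out the pairs with $n\le2$ and $g\le3$.

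## 2. $A_r$-stable curves and their moduli stack

From now on $n\ge1$ and $\mathcal X=\mathcal M^r_{g,n}$. This stack is smooth, irreducible and of finite type. By [Per] and [Tot] it has the form $[Q/G]$ with $Q$ quasi-affine and $G=\mathrm{GL}_N$. The identity component of every stabilizer is a torus [GMP1, Corollary 4.26].

An *$A$-point* is a singular point that is not a node. The *size* of $A_{m-1}$ is $m$.

### 2.1. Blocks and moves

For $3\le m\le r+1$ and $f=x^m+a_2x^{m-2}+\dots+a_m$, let $Z_f$ be the double cover $y^2=f(x)$ of $\mathbb P^1$, smooth at infinity. It has *size* $m$ and genus $h=\lfloor (m-1)/2\rfloor$. It is either irreducible or a union of two smooth rational curves, each containing one point at infinity. For $h\ge2$ the double cover is unique, being the canonical map.

We equip $Z_f$ with *ends*. For odd $m$, the end is the point at infinity. For even $m$, either both points at infinity are ends, and $Z_f$ is a *bridge*, or $h\ge2$ and only one of them is. We call $Z_f$ an *atom* if $f=x^m$. The $A$-points of $Z_f$ are called *interior*.

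**Definition 2.1 (Blocks and letters).** A *block* of a curve $C\in\mathcal X$ is a subcurve identified with some $Z_f$, in such a way that its markings and attaching points are exactly the ends. We also allow *pinched* blocks, obtained from a bridge by crimping one end to an $A$-point of odd size. The *letter* of a block of genus $h$ is:

- $T_h$ if it has one end and size $2h+1$;
- $D_h$ if it has one end and size $2h+2$;
- $N_h$ if it is a non-separating bridge;
- $S_h(b,I)$ if it is a separating bridge, where the side not containing the first marking has genus $b$ and markings $I$.

A side may be a single marking, or the $A$-point at a pinched end. We write $S_h(b)=S_h(b,\emptyset)$.

The letter of an $A$-point is that of the atom which replaces it after a weighted blow-up. So an $A$-point of odd size has kind $T$. One of even size has kind $N$ if it is non-separating, kind $D$ if one side is an unmarked $\mathbb P^1$, and kind $S$ otherwise. The interior $A$-points of a non-atomic block have kind $T$ or $N$ and are smaller than the block.

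A curve is *atomic* if each of its $A$-points is interior to an atom whose ends are nodes or markings. Atoms meeting at nodes form chains, which cannot close up because $n\ge1$.

**Definition 2.2 (Moves).** A *word* is the sequence of letters of a chain of atoms in an atomic curve, taken up to reversal. A *move* $\mu$ is a word with alternating signs, and $-\mu$ has the opposite signs. A *submove* of $\mu$ is a consecutive part whose end letter has sign $-$ on each side where letters were deleted.

An *occurrence* of $\mu$ on $C$ consists of a block for each letter $\beta^+$ and an $A$-point for each letter $\beta^-$, with the given letters, such that:

- the blocks have no common component;
- each of these $A$-points is an end of the neighbouring blocks;
- all other ends of the blocks are nodes or markings.

If $\mu$ occurs on $C$, so do its submoves.

**Definition 2.3 (Frames).** A *frame* on $C$ is a set of non-atomic blocks without common components, together with all $A$-points that are not interior to them. These are the *members* of the frame. We identify an atom with its $A$-point.

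**Lemma 2.4 (Overlaps).** *Let $Z\ne Z'$ be blocks with a common component, not both atoms. After exchanging them, $Z$ is pinched at a point $\tau$ of letter $T_b$, and one of the following holds.*

- *(I) They have the same support, $Z$ has letter $S_1(b)$, and $Z'$ has letter $T_{b+1}$ or $D_{b+1}$.*
- *(II) $Z$ is reducible with letter $S_a(b)$, and $Z'$ is the component containing $\tau$. The block $Z'$ has letter $N_b$ and ends of types $A_{2a_1+1}$ and $A_{2a_2+1}$, where $a=a_1+a_2+1$ and $a_i\ge0$.*
- *(III) They have the same support and letters $S_{a+j}(b)$ and $S_{b+j}(a)$ with $j\in\{0,1\}$, and $Z'$ is pinched at a point of letter $T_a$.*
- *(IV) $Z$ is an atom, and $Z'$ is the component containing $\tau$ and has letter $D_b$.*

*In (I)–(III) neither block is an atom. The $A$-point of an atom is never interior to a non-atomic block.*

*Proof.* Suppose the supports agree. An unpinched block is determined by its support, so we may assume that $Z$ is pinched at $\tau$ and that $\tau$ is interior to $Z'$. Then the support is irreducible. Normalize it at the pinched ends of both blocks. Both hyperelliptic involutions lift, and exactly one of them fixes $\tau$. Hence this normalization has genus $j\le1$. We get (I) if $Z'$ is unpinched, and (III) otherwise.

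Suppose the supports differ, and let $Y$ be a common component. We may assume $Z=Y\cup Y'$. If $Z'=Y\cup Y''$, then $Y\cap Y''$ consists of ends of $Z$ lying on $Y$, so it is a single point. The same holds for $Y\cap Y'$, and both blocks are atoms.

So $Z'=Y$. This curve has positive genus, so $Z$ is pinched on it, and the ends of $Z'$ are the points of $Y\cap Y'$. Two points give (II) and one point gives (IV). The last assertions follow from the list. ∎

### 2.2. Local geometry

Let $E$ be an atomic curve with set of atoms $F$. Then $T=\operatorname{Aut}(E)^\circ=\mathbb G_m^F$. Let $\chi_\beta$ be the character by which $T$ acts at the ends of $\beta$. By [GMP1, §4.3], the deformation space of $E$ is
$$V=V^0\oplus\bigoplus_{\beta\in F}\big(T^1_\beta\oplus \mathrm{Cr}_\beta\big)\oplus\bigoplus_e T^1_e ,$$
where $e$ runs over the nodes that are ends of atoms. The summands are as follows.

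- The invariant part $V^0$ deforms the pointed nodal curve complementary to the atoms.
- The space $T^1_\beta$ parametrizes the curves $Z_f$. Its weights are positive multiples of $\chi_\beta$.
- The crimping space $\mathrm{Cr}_\beta$ has weights that are negative multiples of $\chi_\beta$.
- The line $T^1_e$ has weight $-\sum_{\beta\ni e}\chi_\beta$.

By [AHR] there is a *chart* at $E$. This is a smooth affine $T$-variety $W$ with a fixed point, together with an étale representable map $[W/T]\to\mathcal X$ and an equivariant map $W\to V$ pulled back from an étale map $W/\!/T\to V/\!/T$. We choose it so that the $A$-point $\beta$ persists exactly where $T^1_\beta$ vanishes, and the node $e$ persists exactly where $T^1_e$ vanishes. The *nullcone* is the set of points whose orbit closure contains the fixed point.

Let $C_v$ be the curve given by $v\in W$. Call $\lambda\in\mathbb Q^F$ *tangent* at $v$ if $\lim_{t\to0}\lambda(t)v$ exists after clearing denominators. This means:
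$$\lambda_\beta\ge0\ \text{ if }T^1_\beta(v)\ne0,\qquad \lambda_\beta\le0\ \text{ if }\mathrm{Cr}_\beta(v)\neq0,\qquad \sum_{\beta\ni e}\lambda_\beta\le0\ \text{ if }T^1_e(v)\ne0 .$$
Call $\lambda$ *elementary* if its non-zero entries are $\pm1$, alternating along a chain whose inner nodes all satisfy $T^1_e(v)\ne0$. Such a vector defines a move.

**Proposition 2.5.**

1. *A point $v$ of the nullcone determines a frame on $C_v$ indexed by $F$. The member $\beta$ is a block if $T^1_\beta(v)\neq0$, and an $A$-point otherwise. Every frame on every curve arises in this way, from a pair $(E,Tv)$ that is unique up to isomorphism.*
2. *For such $v$, the isotrivial degeneration given by a tangent vector $\lambda$ depends only on the non-zero numbers $\lambda_\beta$ and the corresponding members.*
3. *For any $v\in W$, an elementary tangent vector gives an occurrence of its move on $C_v$. For $v$ in the nullcone, these are exactly the occurrences made of members of the frame.*
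4. *Every tangent vector is a non-negative combination of elementary tangent vectors supported inside its support.*

*Proof.* We use the following description from [GMP1, §4.3], recalled in [GMP2, §2.4]. In the central fiber of an isotrivial degeneration, $\mathbb G_m$ moves a union of rosaries. According to the sign of the weights of its $T^1$, an $A$-point on a rosary either persists in the general fiber or lies on an atom that deforms to a block. The two behaviours alternate along the rosary. If only one rosary moves, these blocks and $A$-points form an occurrence. This gives the first assertion of (3).

(1) Put $\lambda_\beta=1$ if $T^1_\beta(v)\ne0$, and $\lambda_\beta=-2$ otherwise. This contracts $v$ to the fixed point, and the description above gives the frame.

Conversely, start from a frame. In $C\times\mathbb A^1$, blow up its $A$-points with the weights of $y^2=x^m$, and contract unstable components. The blocks are now attached at nodes or markings, and rescaling $x$ degenerates them to atoms. We reach an atomic curve $E$, and lifting both degenerations to a chart gives $v$. Uniqueness follows from the proof of (2).

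(2) The central fiber is reduced. Besides the surviving components of $C_v$, it has a rational component for each point $p$ that is a point at infinity of a block with $\lambda_\beta>0$, or a branch of an $A$-point with $\lambda_\beta<0$. The valuation of this component is monomial, with value $1$ on $t$ and $|\lambda_\beta|$ on a local parameter at $p$. So two degenerations with the same data agree away from finitely many points. They are $S_2$ with ample log-dualizing sheaf, hence isomorphic.

(3) Consider an occurrence made of members. Its $A$-points have $T^1_\beta(v)=0$, and the nodes at the ends of its blocks have $T^1_e(v)=0$. Its non-atomic blocks have $\mathrm{Cr}_\beta(v)=0$, because $v$ lies in the nullcone. So do its atoms, whose $A$-points need not be blown up in the construction of (1). Hence its vector is tangent, and it is clearly elementary.

(4) Break the chains at the nodes with $T^1_e(v)=0$, and write $\lambda_i=(-1)^iu_i$ along a chain. Each condition for tangency prescribes the sign of some $u_i$ or some $u_i-u_{i+1}$. Decompose $u$ into the indicator functions of the components of the sets $\{u\ge c\}$ and the negatives of those of the sets $\{u\le -c\}$, for $c>0$. Each summand satisfies the same conditions. ∎

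## 3. The substack defined by a rule

**Definition 3.1 (Rules).** A *rule* consists of a set $L$ of letters and a set $\mathfrak A$ of moves with letters in $L$. It must contain $\beta^-$ for all $\beta\in L$, and satisfy the following axioms for all moves with letters in $L$.

- **(R1)** Every submove of a move in $\mathfrak A$ lies in $\mathfrak A$.
- **(R2)** Cut a move $\mu$ into two consecutive parts $\mu'$ and $\mu''$. If two of $\mu'$, $\mu''$, $-\mu$ lie in $\mathfrak A$, then so does the opposite of the third.
- **(R3)** If all proper submoves of $\mu$ lie in $\mathfrak A$, then $\mu$ or $-\mu$ does.
- **(R4)** The following exclusions hold.
  - (a) If $\beta\in L$ and $\alpha$ is a smaller letter of kind $T$ or $N$, then $\alpha\in L$ and $\alpha^+\notin\mathfrak A$.
  - (b) $\mathfrak A$ does not contain both $u\,T_h^+$ and $(-u)\,D_h^-$, for any move $u$, possibly empty.
  - (c) $\mathfrak A$ does not contain both $S_a(b)^-T_b^+$ and $N_{a_1}^+N_b^-N_{a_2}^+$. Here $a=a_1+a_2+1$ with $a_i\ge0$, and a letter $N_0$ is omitted.
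  - (d) $\mathfrak A$ does not contain both $S_{a+j}(b)^-T_b^+$ and $S_{b+j}(a)^-T_a^+$, for $j\in\{0,1\}$.

A move with letters in $L$ is *forbidden* if it is not in $\mathfrak A$. It is *neutral* if it and its opposite both lie in $\mathfrak A$. We let $\mathcal U_{\mathfrak A}$ be the locus of curves whose $A$-points have letters in $L$ and on which no forbidden move occurs.

Fix a rule. Call an occurrence of $\mu$ *good* if $-\mu\in\mathfrak A$. By (R3), every occurrence of a minimal forbidden move is good. The next lemma is the purpose of (R4).

**Lemma 3.2.** *Suppose that the $A$-points of $C$ have letters in $L$. Then $C$ has a frame with letters in $L$ such that every good occurrence is made of its members.*

*Proof.* Let $\mathcal Z$ be the set of non-atomic blocks that belong to good occurrences.

*Step 1: no two blocks of $\mathcal Z$ share a component.* If a block of $\mathcal Z$ is pinched and has letter $S_a(b)$, its occurrence ends with $S_a(b)^+T_b^-$. So $S_a(b)^-T_b^+\in\mathfrak A$ by (R1). We go through Lemma 2.4.

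- Case (III) contradicts (d).
- In case (II), every block containing the second component of $Z$ also contains $Z'$. So the occurrence containing $Z'$ is exactly $N_{a_1}^-N_b^+N_{a_2}^-$, which contradicts (c).
- In case (I), we have $N_b\in L$ by (a). This contradicts (c) with $a=1$.

Thus $\mathcal Z$ defines a frame.

*Step 2: no $A$-point $q$ of a good occurrence $\mu$ is interior to a block $Z'\in\mathcal Z$.* Suppose it is. By (a), $\mu$ does not consist of $q$ alone. By Lemma 2.4, $q$ is not the $A$-point of an atom. So $q$ is an end of a block $Z$ of $\mu$, and $Z$ shares a component with $Z'$. By Step 1, $Z$ is an atom, and we are in case (IV).

Let $\nu$ be a good occurrence containing $Z'$. Then $\mu$ ends with $\gamma^+T_b^-$ and $\nu$ ends with $\gamma^-D_b^+$, where $\gamma$ is the $A$-point of $Z$. Follow both occurrences away from $q$. At each stage they share an $A$-point, with sign $+$ in one and $-$ in the other, and this point lies on an atom. The occurrence with sign $+$ continues exactly when the far end of that atom is an $A$-point. By Lemma 2.4, the other one can continue only with the atom through this next $A$-point.

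Hence one occurrence runs along the other, and if their lengths differ, the shorter one stops at a sign $-$. By (R1) we may truncate $-\mu$ and $-\nu$ to the same length. This produces a pair excluded by (b). ∎

## 4. Models

Let $K=\bigcup_d k((\pi^{1/d}))$, with valuation ring $O$. Fix $x\in\mathcal X(K)$, not necessarily smooth. A *model* of $x$ is an extension of $x$ to $O$.

Let $\mathcal C$ be a model, with a frame $F$ on its special fiber. By Proposition 2.5, $\mathcal C$ lifts to a point $v\in W(O)$ of a chart. The *cell* of $(\mathcal C,F)$ is
$$P=\{\rho\in\mathbb Q^F:\ \pi^\rho v\in W(O)\}.$$
It is a polyhedron defined by inequalities
$$a_\beta\le\rho_\beta\le c_\beta,\qquad \rho_\beta+\rho_\gamma\le\ell_{\beta\gamma}\quad(\beta,\gamma\text{ adjacent}),$$
where the bounds may be infinite.

Each $\rho\in P$ is a model with a frame indexed by $F$, and each of these framed models determines the same cell. The member $\beta$ is a block exactly when $\rho_\beta=a_\beta$. The tangent cone of $P$ at $\rho$ is the cone of Proposition 2.5, so it is spanned by occurrences.

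A segment in $P$ gives a map $\overline{\mathrm{ST}}_R\to\mathcal X$, with $R=k[[\pi^{1/d}]]$, whose closed point is the special fiber at the midpoint. Such a map is determined by its two models, so distinct points of $P$ are distinct models. Conversely, two models joined by such a map lie in a common cell, since the map lifts to a chart containing its closed point.

**Lemma 4.1.** *Let $\mathcal C$ lie in two cells $P$ and $P'$.*

1. *Suppose that $\mathcal C+\lambda\in P$ and that $\lambda$ is supported on members common to the two frames. Then $\mathcal C+\lambda$ lies in $P'$ and is the same model there, and the common members remain common.*
2. *The smallest face containing $\mathcal C$ is the same in $P$ and in $P'$.*

*Proof.* (1) By Proposition 2.5, $\lambda$ is tangent in both charts and defines the same degeneration of the special fiber. This degeneration is one of the two copies of $\Theta$ in the map $\overline{\mathrm{ST}}_R\to\mathcal X$ given by the segment. Charts are étale and $\overline{\mathrm{ST}}_R$ is coherently complete, so the whole map lifts to the chart of $P'$. The frames at its two ends are determined by the frame at its closed point.

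(2) If $\lambda$ and $-\lambda$ are both tangent, then $\lambda$ is supported on $A$-points of atoms. By Lemma 2.4 these belong to every frame, so (1) applies. ∎

Suppose that $a_\beta$ is finite. Choose a model with $\rho_\beta=a_\beta$, and replace the block $\beta$ in its frame by its interior $A$-points. Call the resulting cell $\partial_\beta P$. By Lemma 4.1 it does not depend on the choice, and it contains $\{\rho_\beta=a_\beta\}$ as a union of faces. For distinct members of $P$ these operations commute.

Sizes decrease under $\partial$. So after a bounded number of steps we reach an *initial* cell, in which all $a_\beta=-\infty$.

**Lemma 4.2.**

1. *For every frame on $x$ there is a cell with the same letters, whose recession cone contains every occurrence made of members of that frame.*
2. *There is exactly one initial cell, and its members correspond to the $A$-points of $x$. There are finitely many cells.*

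*Proof.* (1) The frame gives a degeneration of $x$ to an atomic curve $y$ over $K$, with some cocharacter $\lambda$. Glue constant atoms to the stable model of the rest of $y$. This model of $y$ lifts to a $T$-fixed $O$-point of the chart $W$ at its special fiber.

The degeneration lifts too, and gives $v\in W(K)$ with $\lim\lambda(t)v=y$. Then $\pi^{N\lambda}v\in W(O)$ for large $N$, so we obtain a cell. Its recession cone is the cone of tangent vectors at $v$. Now apply Proposition 2.5(3) over $K$.

(2) The frame consisting of all $A$-points of $x$ gives an initial cell. Conversely, in an initial cell all $T^1_\beta(v)$ vanish, so the members are the $A$-points of $x$. The limit as $\rho\to-\infty$ is a $T$-fixed model of the same curve $y$. By uniqueness of stable reduction it is the model used above, up to $T(K)$. So the cell is the same.

Finally, a cell $P$ is determined by a face of some $\partial_\beta P$ and a frame on one fixed model of that face. Finiteness follows by induction. ∎

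### Cores

Let $\Gamma$ be the dual graph of the atomic curve of the initial cell, with each atom drawn as one vertex and the markings drawn as legs. The atomic curve of $\partial_\beta P$ is obtained from that of $P$ by replacing the atom $\beta$ with a block, blowing up its interior $A$-points and contracting unstable components.

Iterating this, every member of every cell acquires a *core*. This is a connected subgraph of $\Gamma$ from which one or two edges or legs leave, its *ends*. Cores are unchanged by $\partial$. Members of one cell have disjoint cores, and adjacent members share an end.

The two ends of a bridge are never separated from each other by a single edge of its core. Indeed, in a non-atomic bridge they lie on one component, or on two components that meet at least twice.

### The height

Fix a rule. An *$L$-cell* is a cell whose letters lie in $L$. By (a), this property is preserved by $\partial$. The models in $L$-cells are exactly those whose $A$-points have letters in $L$.

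Form a graph whose vertices are the edges and legs of $\Gamma$. A member of an $L$-cell with two ends gives a link between them. A member of kind $T$ or $D$ with end $e$ gives a link from $e$ to an extra vertex $(e,T)$ or $(e,D)$.

This graph is a rooted forest, in which every chain of members is a vertical path and every vertical path is a word. To see this, recall that no single edge of a core separates its ends.

- A separating edge or leg is the inner end of at most one link. The outer end of that link must be the next separating edge or leg on the way to the first marking.
- For the same reason, a non-separating edge is an end of at most one link on each side. These links cannot close up, since their cores carry no markings.

Lemma A.2 now gives a weight $w$ for each link. Every occurrence $\mu$ in an $L$-cell then satisfies:

$(\ast)$ *If $\mu\in\mathfrak A$, then $w(\mu)\le0$, with equality exactly when $\mu$ is neutral. If $\mu$ is minimal forbidden, then $w(\mu)>0$.*

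Define the *height* $H$ on each $L$-cell as an affine function with slopes $w$. We normalize it arbitrarily on the initial cell, and require it to agree on $P$ and $\partial_\beta P$ along $\{\rho_\beta=a_\beta\}$. This is consistent because the operations $\partial$ commute.

The height depends only on the model. Indeed, every cell containing $\mathcal C$ reduces, through cells containing $\mathcal C$, to the one whose frame at $\mathcal C$ has no blocks.

## 5. Good moduli properties of $\mathcal U_{\mathfrak A}$

Call a model *stable* if its special fiber lies in $\mathcal U_{\mathfrak A}$. In this section all cells are $L$-cells. Let $P(\mathcal C)$ be the cell of the frame given by Lemma 3.2. Let $\operatorname{Top}P$ be the face of $P$, possibly empty, on which $H$ is maximal.

**Lemma 5.1.** *Let $\mathcal C\in P$.*

1. *If $P$ contains a model higher than $\mathcal C$, then so does $P\cap P(\mathcal C)$.*
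2. *If $\mathcal C\in\operatorname{Top}P$, then $\operatorname{Top}P\subset P(\mathcal C)$.*
3. *If $\mathcal C$ is stable, then $\mathcal C\in\operatorname{Top}P$. If $\mathcal C\in\operatorname{Top}P(\mathcal C)$, then $\mathcal C$ is stable.*

*Proof.* (1) Some occurrence in $P$ has positive weight, so it is forbidden. A minimal forbidden submove is good and has positive weight. Apply Lemma 4.1 to it.

(2) By $(\ast)$, no occurrence in $P$ at $\mathcal C$ is forbidden. Hence a direction of weight zero is a combination of neutral occurrences. These are good, so Lemma 4.1 applies.

(3) This follows from $(\ast)$, because every minimal forbidden occurrence lies in $P(\mathcal C)$. ∎

**Proposition 5.2.** *If $\mathcal C$ is stable, it is a global maximum of $H$, and the stable models are exactly the points of $\operatorname{Top}P(\mathcal C)$.*

*Proof.* Let $H(\mathcal C')\ge H(\mathcal C)$. Using $\partial$ and the initial cell, join $\mathcal C$ to $\mathcal C'$ by a sequence of models in which consecutive terms lie in a common cell.

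By Lemma 4.1(2), we may move any intermediate term upwards in its smallest face. So we may assume that all heights below $H(\mathcal C)$ lie in the finite set of maxima of $H$ on faces of cells. Choose such a sequence whose least height $h$, if it is below $H(\mathcal C)$, is as large as possible.

Suppose $h<H(\mathcal C)$. Consider a maximal run $\mathcal C_i,\dots,\mathcal C_j$ of terms of height $h$. Call a model *high* if its height exceeds $h$. By Lemma 5.1(1), $P(\mathcal C_i)$ shares a high model with the cell joining $\mathcal C_{i-1}$ to $\mathcal C_i$.

Assume that $P(\mathcal C_l)$ contains a high model, and let $P$ be the cell joining $\mathcal C_l$ to $\mathcal C_{l+1}$. There are two cases.

- If $P$ contains a high model, then by Lemma 5.1(1) it shares one with $P(\mathcal C_l)$ and one with $P(\mathcal C_{l+1})$.
- Otherwise $\mathcal C_{l+1}\in P(\mathcal C_l)$ by Lemma 5.1(2). Then $P(\mathcal C_l)$ shares a high model with $P(\mathcal C_{l+1})$, by Lemma 5.1(1).

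So every run can be bypassed through high models. This contradicts the choice of $h$.

Thus all terms have height at least $H(\mathcal C)$. Suppose that $\mathcal C_i$ is stable of height $H(\mathcal C)$. By Lemma 5.1, $\mathcal C_{i+1}\in\operatorname{Top}P(\mathcal C_i)\subset P(\mathcal C_{i+1})$. Since $\mathcal C_i$ is stable, it maximizes $H$ on $P(\mathcal C_{i+1})$, and so does $\mathcal C_{i+1}$. Hence $\mathcal C_{i+1}$ is stable, and by symmetry the two top faces coincide.

By induction, $\mathcal C'$ is stable and lies in $\operatorname{Top}P(\mathcal C)$. The proposition follows. ∎

**Theorem 5.3.** *The curve $x$ has a stable model if and only if $x\in\mathcal U_{\mathfrak A}$. In that case the stable models form a face of a cell.*

*Proof.* Suppose $x\in\mathcal U_{\mathfrak A}$. Then the initial cell is an $L$-cell. By Proposition 2.5(3) and (4), the recession cone of any $L$-cell is spanned by occurrences on $x$. These have weight at most $0$, so $H$ is bounded above on each of the finitely many cells. A global maximum exists, and it is stable.

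Conversely, suppose there is a stable model. Then the initial cell is an $L$-cell, so the $A$-points of $x$ have letters in $L$. If a minimal forbidden move occurred on $x$, then Lemma 4.2(1) would give a ray along which $H$ is unbounded. This contradicts Proposition 5.2. ∎

Embed $Q$ equivariantly as an open subset of an affine $G$-variety $Y$. Maps from $\Theta_R\setminus0$ and $\overline{\mathrm{ST}}_R\setminus0$ extend uniquely to $[Y/G]$. So we may test both valuative criteria after extending $R$. Enlarging $k$, we may take $R=k[[\pi]]$.

**Lemma 5.4.** *Let $\mathcal U=[Q'/G]\subset\mathcal X$ be open and $\mathsf S$-complete, and suppose it satisfies the existence part of the valuative criterion for properness. Then $\mathcal U$ is $\Theta$-complete.*

*Proof.* A map $\Theta_R\setminus0\to\mathcal U$ is given by a cocharacter $\lambda$ of $G$ and a point $z\in Q'(R)$, such that $y=\lim\lambda(t)z\in Y(R)$ has generic point in $Q'$. We must show that its special point $y_0$ lies in $Q'$.

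After extending $R$, there is $\gamma\in G(R[1/\pi])$ with $\gamma y\in Q'(R)$. Take the closure of the image of $\gamma\lambda\gamma^{-1}$ in the stabilizer of $\gamma y$ over $R$. It is flat, hence smooth. Its special fiber contains no $\mathbb G_a$, so its identity component is a torus. Thus $\gamma\lambda\gamma^{-1}$ extends over $R$ and is $G(R)$-conjugate to $\lambda$.

We may therefore assume that $\gamma$ centralizes $\lambda$. By the Cartan decomposition in the centralizer, we may further assume that $\gamma=\sigma(\pi)$ for a cocharacter $\sigma$ commuting with $\lambda$.

For large $N$, the point $(\sigma+N\lambda)(\pi)z$ is congruent to $\sigma(\pi)y$ modulo $\pi$, so it lies in $Q'(R)$. By $\mathsf S$-completeness, $\lim(\sigma+N\lambda)(t)z_0\in Q'$. For large $N$ this limit equals $\lim\sigma(t)y_0$. Since $Q'$ is open and invariant, $y_0\in Q'$. ∎

*Proof of part (1) of the Main Theorem.* There are finitely many moves, and the curves on which a given move occurs form a constructible set. So $\mathcal U_{\mathfrak A}$ is constructible. By Theorem 5.3 it is stable under generization, hence open.

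The same theorem gives the existence of limits. It also gives $\mathsf S$-completeness, because the segment between two stable models consists of stable models. Lemma 5.4 gives $\Theta$-completeness. By [AHLH, Theorem A], a finite type stack with affine diagonal in characteristic $0$ that has these three properties admits a proper good moduli space. ∎

## 6. Every compactification comes from a rule

Assume that $n\ge3$ or $g\ge4$, and let $\mathcal U$ be a compactification. By [AHLH] it is $\Theta$-complete and $\mathsf S$-complete. Let $L$ be the set of letters of $A$-points on curves of $\mathcal U$. Let $\mathfrak A_{\mathcal U}$ be the set of moves with letters in $L$ that occur on curves of $\mathcal U$. It satisfies (R1).

The curves with an occurrence of $\mu$ form an irreducible family. Its general member $C_\mu$ has general smooth blocks, a general smooth complement and general crimping data. So a move $\mu$ with letters in $L$ lies in $\mathfrak A_{\mathcal U}$ if and only if $C_\mu\in\mathcal U$.

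**Lemma 6.1.** *In any cell, the models with special fiber in $\mathcal U$ form a face $\Phi$, possibly empty. If $\nu,-\nu\in\mathfrak A_{\mathcal U}$, then:*

1. *every occurrence of $\nu$ at a point of $\Phi$, made of members of the cell, is tangent to $\Phi$;*
2. *every specialization of $C_\nu$ in $\mathcal U$ has a block of letter $\beta$ for each $\beta^+$ in $\nu$, and an $A$-point of letter $\beta$ for each $\beta^-$.*

*Proof.* The set $\Phi$ is convex by $\mathsf S$-completeness, and it is a union of closed faces by openness. So it is a face.

The curves $C_\nu$ and $C_{-\nu}$ degenerate, with opposite weights, to the general curve $y$ carrying the corresponding rosary. In a chart, an arc $v_++\pi v_-$ with $v_\pm$ general in the two basins gives two models with special fibers in $\mathcal U$. Hence $y\in\mathcal U$.

By $\Theta$-completeness, the degeneration of $C_\nu$ now extends, inside $\mathcal U$, along any specialization of $C_\nu$ in $\mathcal U$. Applied to a specialization of occurrences, this gives (1). The $A$-points on the rosary are equisingular along the family of central fibers, since their $T^1$ has no invariants. This gives (2). ∎

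### 6.1. The exclusions

**Proposition 6.2.** *The pair $(L,\mathfrak A_{\mathcal U})$ satisfies (R4). Moreover, $S_1(1)\notin L$.*

*Proof.* For (a), (b) and (c) we use one argument. We exhibit moves $\kappa$ and $\nu$ such that $C_\kappa$ is a specialization of $C_\nu$ that violates the conclusion of Lemma 6.1(2). Then $\kappa$ and $-\nu$ cannot both lie in $\mathfrak A_{\mathcal U}$.

(a) Take $\kappa=\beta^-$ and $\nu=\alpha^-$. An $A$-point deforms to any smaller one lying on an irreducible curve. This also shows that $\alpha\in L$.

(b) Take $\kappa=uT_h^+$ and $\nu=uD_h^+$. Move the attaching point of the tail off the Weierstrass point. The curve $C_\kappa$ has no block $D_h$.

(c) Take $\kappa=S_a(b)^-T_b^+$ and $\nu=N_{a_1}^-N_b^+N_{a_2}^-$. Let $s$ be an anti-invariant coordinate on the tail at its end. The two sides of $C_\kappa$ are glued along $s^{a+1}=0$. Glue them instead along $(s-\epsilon)^{a_1+1}(s+\epsilon)^{a_2+1}=0$. The curve $C_\kappa$ has no block $N_b$.

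(d) Put $\mu=S_{a+j}(b)^+T_b^-$ and $\nu=S_{b+j}(a)^+T_a^-$, and suppose that $-\mu,-\nu\in\mathfrak A_{\mathcal U}$. Take a smooth curve of genus $j$ with three points $o,p,p'$. For $j=1$ we take them to form a subgroup of order three. There is an involution that exchanges $o$ and $p$ and fixes $p'$, and another that exchanges $o$ and $p'$ and fixes $p$.

Crimp $p$ to $A_{2b}$ and $p'$ to $A_{2a}$, each compatibly with the involution fixing it. Attach the result at $o$ to a general complement, or mark $o$ if the complement is empty. Both $\mu$ and $\nu$ occur on this curve $C$.

Consider the two smooth loci of deformations of $C$ along which these occurrences persist. They lie in the locus where $o$ persists. Inside it, the tail has $3(a+b+j)-2$ moduli, and the two loci have $2(a+j)+b-1$ and $2(b+j)+a-1$. Their scheme-theoretic intersection parametrizes configurations of the kind just described. It is smooth with $j$ moduli, which is the expected number. So the loci meet transversally there.

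Each locus is cut out by the coordinates of negative weight in the corresponding chart, and the only equation they share is that of the node. We can therefore choose a smoothing $x$ of $C$ along which all these coordinates have valuation equal to the absolute value of their weight, with general leading coefficients. Twisting by $\mu$ and by $\nu$ gives two models whose special fibers are general curves $C_{-\mu}$ and $C_{-\nu}$. Both lie in $\mathcal U$.

By $\mathsf S$-completeness, the two models lie in a common cell. Their separating $A$-points cannot be interior to blocks, so both are members of this cell. But their cores are distinct and contain the same vertex next to $o$. This is a contradiction.

Finally, $S_1(1)^-T_1^+$ occurs on $C_{S_1(1)^-}$. So $S_1(1)\in L$ would contradict (d) with $a=b=1$ and $j=0$. ∎

### 6.2. Forced letters

Three kinds of general curve are themselves blocks: tails of genus one, tails of genus two, and genus one bridges ending at a marking. We call their letters *forced*. They are $T_1$, $D_2$, and the letters $S_1(b,I)$ with a marking as an end. Under our hypothesis on $(g,n)$, no forced letter is a whole curve, and no two are adjacent.

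Suppose that $\mu\in\mathfrak A_{\mathcal U}$ and that a forced letter $f\in L$ can be appended to one end of its word. Looking at $C_\mu$, we see:

$(\dagger)$ *If that end has sign $-$, then $\mu f^+\in\mathfrak A_{\mathcal U}$. If it has sign $+$, then $f^+\in\mathfrak A_{\mathcal U}$.*

**Lemma 6.3.** *Let $\omega$ be a word not containing $S_1(1)$. There is a smooth curve $x\in\mathcal U(K)$ with a cell*
$$P=\{\rho\in[0,1]^\omega:\ \rho_\beta+\rho_\gamma\le1\text{ for adjacent }\beta,\gamma\}$$
*having the following property. On the special fiber of any model in $P$, every non-atomic block is a member, or has a forced letter that can be appended to $\omega$.*

*Proof.* Take a general atomic curve whose atoms form the chain $\omega$. In its chart, let the coordinates of each $T^1_\beta$ be general constants, and those of $V^0$ general multiples of $\pi$. Let each remaining coordinate be a general constant times $\pi^d$, where $d$ is the absolute value of its weight for $\rho=(1,\dots,1)$, except that we take $d=1$ for every node. This gives $x\in\mathcal U(K)$ and the stated cell.

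The components of a special fiber are general members, general components of the complement, and rational components of rosaries. A block $Z$ with no interior $A$-point is of one of the first two types, and so satisfies the conclusion.

Suppose that $Z$ is non-atomic and has an interior $A$-point $\beta$. If $\rho_\beta<1$, then $\beta$ lies on an atom, contrary to Lemma 2.4. So $\rho_\beta=1$, and its crimping datum is general. There are two possibilities.

- The point $\beta$ has letter $T_b$ and lies on the neighbouring member. We are then in case (I) of Lemma 2.4. A general crimping datum is compatible with the involution only for $b=1$, which is excluded.
- The block $Z$ is the whole curve, so $n\le2$. Blocks of genus $g$ have at most $2g<3g-3+n$ moduli, and the $A$-point imposes the same number of conditions on blocks as on all curves. This contradicts generality. ∎

Call a forced letter $f\in L$ *compulsory* if $f^+\notin\mathfrak A_{\mathcal U}$. A move with letters in $L$ is *reduced* if it contains no compulsory letter. For any move $\mu$, let $\mu^\circ$ be obtained by deleting the compulsory letters. Let $\bar\mu$ be obtained by appending all the compulsory letters that fit. Put
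$$\mathfrak B=\{\mu\text{ reduced}:\ \bar\mu\in\mathfrak A_{\mathcal U}\}.$$

**Proposition 6.4.** *The set $\mathfrak B$ satisfies (R1), (R2) and (R3) on reduced moves.*

*Proof.* (R1) follows from $(\dagger)$ and the same axiom for $\mathfrak A_{\mathcal U}$.

(R3) Suppose that all proper submoves of $\mu$ lie in $\mathfrak B$. Append to its word all forced letters of $L$ that fit, and apply Lemma 6.3. By induction along $\partial$, every $L$-cell of $x$ is a face of $P$. By properness, the face $\Phi\subset P$ of Lemma 6.1 is non-empty.

On $\Phi$, an appended compulsory letter $f$ with neighbour $\beta$ satisfies $\rho_f=1-\rho_\beta$, since otherwise $f^+$ would occur. Any other appended letter is neutral, so we can lower its coordinate to $0$ inside $\Phi$. Thus $\Phi$ meets the face $P^\circ$ defined by these equations. The vertices of $P^\circ$ are the $0/1$-vectors indexed by the letters of $\mu$ with no two adjacent entries equal to $1$.

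Let $\rho^\mu$ be the vertex that is $0$ at the signs $+$ and $1$ at the signs $-$. Choose a vertex $\rho$ of $\Phi\cap P^\circ$ that differs from $\rho^\mu$ in as few places as possible. If $\rho=\rho^\mu$, then $\bar\mu$ occurs at $\rho$, and we are done.

Otherwise, let $\nu$ be the part of $\mu$ on a maximal interval where the two differ. It is a submove, because $\rho$ has no adjacent entries $1$. The move $-\nu$, extended by the compulsory letters at the ends it shares with $\mu$, occurs at $\rho$. Its other ends have sign $+$, so by $(\dagger)$ no compulsory letter fits there. Hence $-\nu\in\mathfrak B$.

If $\nu\ne\mu$, then $\bar\nu$ is neutral, and $\rho-\bar\nu\in\Phi$ contradicts the choice of $\rho$. So $-\mu\in\mathfrak B$.

(R2) Name the two parts so that $\mu'$ has sign $-$ at the cut and $\mu''$ has sign $+$. Then $-\mu''$ is a submove of $-\mu$, which settles one of the three implications.

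Next suppose that $\mu'',-\mu\in\mathfrak B$. A compulsory letter can fit at the cut only if it is $D_2$ and one of the parts is $T_2^\pm$. This is excluded by (a) if $\mu''=T_2^+$, and by (b) if $\mu'=T_2^-$. So $\bar\mu=\bar\mu'\bar\mu''$, and $\bar\mu''$ is neutral.

Choose a cell and a point $\rho\in\Phi$ at which $-\bar\mu$ occurs. For small $\epsilon>0$ we have $\rho-\epsilon\bar\mu''\in\Phi$, and $-\bar\mu'$ occurs there. Hence $-\mu'\in\mathfrak B$.

Finally, suppose that $\mu',\mu''\in\mathfrak B$ and $\mu\notin\mathfrak B$. A minimal submove outside $\mathfrak B$ must cross the cut, so we may assume that it is $\mu$. Then $-\mu\in\mathfrak B$ by (R3). By the previous case, both parts are neutral. Moving along them in turn gives $\rho-\epsilon\bar\mu\in\Phi$. The move $\bar\mu$ occurs there, a contradiction. ∎

### 6.3. Construction of the rule

*Proof of part (2) of the Main Theorem.* Call an end of a word *special* if one of the two sides into which it cuts the curve can be filled by a compulsory letter. Let $e(\nu)$ be the sum of the signs of $\nu$ at its special ends. Regard the empty move as an element of $\mathfrak B$. Declare that $\mu\in\mathfrak A$ if every submove $\nu$ of $\mu$ satisfies
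$$\nu^\circ\in\mathfrak B,\qquad\text{and}\qquad e(\nu)\le0\ \text{ whenever }-\nu^\circ\in\mathfrak B .$$
By $(\dagger)$ and (a), a move of $\mathfrak A_{\mathcal U}$ never has sign $+$ at a special end. It follows that $\mathfrak A_{\mathcal U}\subset\mathfrak A$.

*Axioms (R1)–(R3).* Fix a word. By Proposition 6.4 and Lemma A.2, there is a weight $w$ that realizes $\mathfrak B$ on its reduced part. Set $w=0$ on the compulsory letters. Now add a small $\epsilon>0$ to the weight of each letter, once for each of its special ends. The new weight of a move $\nu$ is $w(\nu^\circ)+\epsilon\, e(\nu)$. So $\mathfrak A$ is given on this word by the new weight, and Lemma A.1 applies.

*Axiom (R4).* If $\mu\in\mathfrak A$ and $\mu^\circ$ is non-empty, then $\bar\mu\in\mathfrak A_{\mathcal U}$. Passing to $\bar\mu$ turns a pair of type (b) into another such pair. Each move in (c) and (d) is a submove of its extension. So (b), (c) and (d) follow from Proposition 6.2.

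The same holds for (a), except when $n=1$, $\alpha=T_{g-1}$, and the letter $f=S_1(g-1)$ is compulsory. In that case $\alpha^+\in\mathfrak A$ would give $f^-\alpha^+\in\mathfrak A_{\mathcal U}$. Since $L$ contains a larger letter, it contains $N_{g-1}$, $D_{g-1}$ or $S_{g-1}(1)$. By $(\dagger)$, these contradict (c), (b) and (d) respectively.

*Equality.* We have shown that $\mathfrak A$ is a rule and that $\mathcal U\subset\mathcal U_{\mathfrak A}$. Let $C\in\mathcal U_{\mathfrak A}$, and choose a model with special fiber $C$ and generic fiber $x\in\mathcal U$. The stable models of $x$ form a face $\Psi$. By properness, those with special fiber in $\mathcal U$ form a non-empty face $\Phi\subset\Psi$.

The tangent cone of $\Psi$ at a point of $\Phi$ is spanned by occurrences $\mu$ such that both $\mu$ and $-\mu$ occur in $\mathcal U_{\mathfrak A}$. By openness, $C_\mu$ and $C_{-\mu}$ lie in $\mathcal U_{\mathfrak A}$. If a compulsory letter $f$ could be appended to $\mu$, then $f^+$ would occur on one of them. So $\mu=\bar\mu$, and hence $\pm\mu\in\mathfrak A_{\mathcal U}$.

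By Lemma 6.1, $\mu$ is tangent to $\Phi$. Thus $\Phi=\Psi$ and $C\in\mathcal U$. ∎

**Remark 6.5.** The proof attaches a canonical rule to each compactification. Different rules can give the same stack, but only because of forced letters. Indeed, let $\mu$ be a move with letters in $L\setminus\{S_1(1)\}$ to which no forced letter can be appended. By Lemma 6.3 at the vertex $\rho^\mu$, the only moves occurring on $C_\mu$ are the submoves of $\mu$. So for any rule, $\mu\in\mathfrak A$ if and only if $C_\mu\in\mathcal U_{\mathfrak A}$.

**Remark 6.6.** By Proposition 6.2, no compactification contains an elliptic tail attached at a tacnode. The obstruction is easy to see. Smooth a curve having a rational tail that carries two elliptic tails. One can contract the rational component together with either elliptic tail, and the two resulting models lie in no common cell.

For $r=3$ this leaves two maximal compactifications, $\overline{\mathcal M}_{g,n}(9/11)$ and $\overline{\mathcal M}_{g,n}(7/10)$. The introduction of [GMP2] quotes three maximal open substacks from [Gor]. We have not compared the two lists.

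## 7. Examples and consequences

For a function $w\colon L\to\mathbb Q_{\ge0}$, let $\mathfrak A(w)$ be the set of moves all of whose submoves have weight at most $0$. By Lemma A.1, it is a rule as soon as it satisfies (R4).

*Proof of Corollary (1).* For $(g,n)=(1,1)$, [GMP2] takes $\mathcal U^r_{1,1}=\mathcal M^r_{1,1}$, which is given by $w=0$. In the other cases let $L$ consist of all letters. Let $w=1$ on the letters of kind $T$ or $N$ of size at most $r$, and $w=0$ on the others. Then (R4) is immediate.

A forbidden move has a submove of one of two types.

- It is $T_h^+$ or $S_a(h)^-T_h^+$ with $h<r/2$.
- It is a move of kind $N$ whose letters have size at most $r$ and whose ends have sign $+$, possibly extended at either end by a letter $N_{(r-1)/2}^-$.

For the second type, cut the move at the letters $N_{(r-1)/2}^-$ and take a piece of positive weight.

These are the configurations excluded by conditions $(t_r)$, $(c_r)$ and $(d_r)$ of [GMP2], and their condition $(e_r)$ is empty for $n\geq1$. So $\mathcal U^r_{g,n}\subset\mathcal U_{\mathfrak A(w)}$. Conversely, every curve violating these conditions deforms to one with a forbidden move, by smoothing its hyperelliptic subcurves. Since $\mathcal U_{\mathfrak A(w)}$ is open, equality holds. ∎

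*Proof of Corollary (2).* For fixed $n$, the number of moves is at most exponential in $g$. This gives the upper bound.

For the lower bound take $L=\{T_1,N_1,T_2,N_2\}$, with $w(T_h)=1$, $w(N_1)=2$ and $w(N_2)=3$. Consider the words
$$\omega=N_1N_2\,B_1\cdots B_s\,N_2N_1,\qquad B_i\in\{N_1N_1,\ N_2N_2\},$$
whose total genus is the even number among $g-1$ and $g-2$. Exponentially many of them are not palindromes.

The alternating partial sums of the weights along $\omega$ are $0,2,-1,\dots,-1,2,0$, and they vanish only at the two ends. So both moves $\pm\mu$ on $\omega$ lie in $\mathfrak A(w)$. Perturb the weight of the first letter of $\omega$ slightly. This changes nothing on proper subwords, and it forbids whichever of $\pm\mu$ we choose.

Make these choices independently for all non-palindromic $\omega$, taken up to reversal. Extend to the longer words, if there are any, by Remark A.3. Axiom (R4) is clear. By Remark 6.5 the resulting compactifications are distinct.

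It remains to see that their moduli spaces are not schemes. Let $\mu\in\mathfrak A$ be one of the chosen moves, so that $-\mu\notin\mathfrak A$. The weight of a line bundle of $\mathcal X$ on an atom depends only on its letter, because the curves carrying such an atom form a connected family. The move $\mu$ has the same letters with sign $+$ as with sign $-$. So every line bundle has weight zero on the degeneration of $C_\mu$.

Suppose the image of $C_\mu$ had an affine neighbourhood. Its preimage would be affine over the smooth stack $\mathcal X$, and hence the complement of a Cartier divisor. The equation of this divisor has weight zero and does not vanish at $C_\mu$. So it does not vanish at the central fiber either. But $-\mu$ occurs on the central fiber, a contradiction. ∎

*Proof of Corollary (3).* We may assume $g\ge4$, since otherwise no worse singularity exists. By (a), it suffices to show that $N_3\notin L$.

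Pull back an ample line bundle from the moduli space, and extend it to $\mathcal X$ so that its sections extend. By [AC], its rational class is $a\lambda-b\delta_0$ plus a combination of $\psi$-classes and separating boundary divisors.

Suppose $N_3\in L$, and consider the degeneration of $C_{N_3^-}$. By [AFS], the classes $\lambda$ and $\delta_0$ have weights $6$ and $54$ on it, and the other classes have weight $0$. Some section does not vanish at $C_{N_3^-}$. Its order of vanishing on the central fiber is $54b-6a$, so $a\le9b$.

Now take a general pencil of plane cubics. Attach it along three base points to a fixed general $n$-pointed curve of genus $g-3$. These curves have no blocks and no $A$-points, so they are closed points of every compactification. The family has $\lambda=1$ and $\delta_0=9$, and the other classes have degree $0$. Ampleness gives $a>9b$, a contradiction. ∎

## Appendix A. Combinatorics of moves

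A *weight* $w$ on a word assigns a rational number to each of its letters, where repeated letters may receive different numbers. We put $w(\mu)=\sum\pm w(\beta)$. Let $\mathfrak A(w)$ be the set of moves on subwords all of whose submoves have weight at most $0$.

**Lemma A.1.** *The set $\mathfrak A(w)$ satisfies (R1), (R2) and (R3).*

*Proof.* (R1) is clear.

For (R3), suppose that $\mu\notin\mathfrak A(w)$ while its proper submoves lie in $\mathfrak A(w)$. Then $w(\mu)>0$. If $-\nu$ is a submove of $-\mu$, then $\nu$ is obtained from $\mu$ by deleting at most two proper submoves. So $w(\nu)\ge w(\mu)>0$, and $-\mu\in\mathfrak A(w)$.

For (R2), let $\mu'$ have sign $-$ at the cut. One implication follows from (R1), as $-\mu''$ is a submove of $-\mu$.

Suppose $\mu',\mu''\in\mathfrak A(w)$. Every submove of $\mu$ is a submove of one part, or a concatenation of submoves of both. So $\mu\in\mathfrak A(w)$.

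Suppose $\mu'',-\mu\in\mathfrak A(w)$, and let $\nu$ be a submove of $-\mu'$. Either $\nu$ is a submove of $-\mu$, or $\nu(-\mu'')$ is. In the second case $w(\nu)\le w(\mu'')\le0$. So $-\mu'\in\mathfrak A(w)$. ∎

**Lemma A.2.** *Let $\mathfrak A$ satisfy (R1), (R2) and (R3). Consider a finite rooted forest whose edges carry letters of $L$, such that every vertical path is a word. Then there are weights $w$ on the edges for which $(\ast)$ holds for all moves on vertical paths. In particular, $\mathfrak A=\mathfrak A(w)$ on each such path.*

*Proof.* We look for a function $s$ on the vertices. We then give an edge the weight $s(i)-s(j)$, where $i$ is its vertex of even depth and $j$ is its vertex of odd depth.

Let $i\ne j$ lie on a common vertical path. Let $\mu_{ij}$ be the move between them whose weight is $s(j)-s(i)$, so that $\mu_{ji}=-\mu_{ij}$. Write $i\to j$ if $\mu_{ij}\in\mathfrak A$. Axiom (R2) says that this relation is transitive on each vertical path.

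We claim that every arrow in a directed cycle can be reversed. Argue by induction on the length of a simple cycle, the case of length two being clear. Let $j$ be a deepest vertex of the cycle, with $i\to j\to l$. The vertices $i,j,l$ lie on one vertical path, so $i\to l$. By induction, this arrow and all the remaining ones can be reversed. Transitivity then gives $j\to i$ and $l\to j$.

We can therefore choose $s$ constant along reversible arrows and strictly decreasing along the others. This proves the first half of $(\ast)$. If $\mu$ is minimal forbidden, then by (R3) the move $-\mu$ lies in $\mathfrak A$ and is not neutral. So $w(\mu)>0$. ∎

**Remark A.3.** Suppose that $\mathfrak A$ is given only on the proper subwords of a word $\omega$, and satisfies (R1)–(R3) there. The same proof applies, taking for $j$ an end vertex of $\omega$ whenever the cycle contains one. It gives a weight $w$ on $\omega$ that realizes $\mathfrak A$ on all proper subwords. If $\omega$ is a palindrome, we average $w$ with its mirror image. Then $\mathfrak A(w)$ extends $\mathfrak A$ to $\omega$. So solutions of (R1)–(R3) can be built one word at a time, and the construction never gets stuck.

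## References

[AC] E. Arbarello, M. Cornalba, *The Picard groups of the moduli spaces of curves*, Topology 26 (1987).

[AFS] J. Alper, M. Fedorchuk, D. I. Smyth, *Singularities with $\mathbb G_m$-action and the log minimal model program for $\overline M_g$*, arXiv:1010.3751.

[AFSW] J. Alper, M. Fedorchuk, D. I. Smyth, F. van der Wyck, *Second flip in the Hassett–Keel program: a local description*, Compositio Math. 153 (2017).

[AHLH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[AHR] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020).

[BDLP] L. Battistella, A. Di Lorenzo, M. Pernice, *The unbearable projectivity of being a good moduli space of Gorenstein curves of genus one with non-colliding markings*, arXiv:2610.08742.

[BH] F. Berchtold, J. Hausen, *Bunches of cones in the divisor class group*, arXiv:math/0304055.

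[BKN] S. Bozlee, B. Kuo, A. Neff, *A classification of modular compactifications of the space of pointed elliptic curves by Gorenstein curves*, arXiv:2105.10582.

[CTV] G. Codogni, L. Tasin, F. Viviani, *On the first steps of the minimal model program for the moduli space of stable pointed curves*, arXiv:1808.00231.

[GMP1] D. Gori, L. Modin, M. Pernice, *The local geometry of the stack of $A_r$-stable curves*, arXiv:2603.29853.

[GMP2] D. Gori, L. Modin, M. Pernice, *Obstructions to the existence of good moduli spaces of $A_r$-stable curves*, arXiv:2607.12059.

[GMP3] D. Gori, L. Modin, M. Pernice, *The moduli space of admissible $A_r$-stable curves*, arXiv:2612.14163.

[Gor] D. Gori, *Alternative compactifications of $M_{g,n}$ via cluster algebras and their birational geometry*, PhD thesis, Sapienza Università di Roma, 2026.

[Per] M. Pernice, *The moduli stack of $A_r$-stable curves*, arXiv:2302.10877.

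[Smy] D. I. Smyth, *Towards a classification of modular compactifications of $\mathcal M_{g,n}$*, Invent. Math. 192 (2013).

[Tot] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004).
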